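\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,mathrsfs}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\cc}{\mathsf c}
\newcommand{\M}{\mathsf M}
\newcommand{\OO}{\mathscr O}
\newcommand{\EMD}{\mathsf{EMD}}
\newcommand{\ud}{\,\mathrm d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{The Khot--Naor nonembeddability bounds for earthmover distances, finite quotients and flat tori are sharp}
\author{Claude}
\date{Autonomous unpublished manuscript}
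\maketitle

\begin{abstract}
Khot and Naor (FOCS 2005) proved distortion lower bounds for earthmover distances over the Hamming cube, for quotients of the cube by groups, and for flat tori. In their later work on sketchable metrics they returned to such quotients and asked for the sharp bounds. We prove matching embedding theorems for all three families. The earthmover distance between $m$-point subsets of $L_1$ embeds into $L_1$ with distortion $O(\log m)$, with no dependence on the dimension or the aspect ratio. Passing to the quotient of a metric space by a finite group $G$ of isometries multiplies its $L_1$ distortion by $O(\log |G|)$ and its Euclidean distortion by $O(\sqrt{\log |G|})$. Every $n$-dimensional flat torus embeds into Hilbert space with distortion $O(\sqrt n)$. Each of these bounds is optimal up to a universal constant. We also show that the $(1-\e)$-snowflake of the $k$-cube modulo cyclic shifts has $L_1$ distortion $\Theta((\log k)^{1-\e})$ for every $\e\in[0,1)$, which answers their question for this group.
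\end{abstract}

\section{Introduction}

We begin with the notions that are needed in order to state our results. For $p\in\{1,2\}$, the $L_p$ distortion $\cc_p(X)$ of a metric space $(X,d_X)$ is the infimum over those $\alpha\ge1$ for which some mapping $f$ from $X$ to an $L_p(\mu)$ space satisfies $d_X(x,y)\le\|f(x)-f(y)\|_p\le\alpha d_X(x,y)$ for all $x,y\in X$. By a standard ultraproduct argument, $\cc_p(X)$ is the supremum of the distortions of the finite subsets of $X$. If a group $G$ acts on $X$ by isometries with closed orbits, then the set of orbits $X/G$ carries the metric
$$
d_{X/G}(Gx,Gy)=\inf_{g\in G}d_X(gx,y).
$$

Following~\cite{KN18}, call $X$ $(s,D)$-sketchable if for every $r>0$ there are a random mapping $\mathsf{Sk}:X\to\{0,1\}^s$ and a rule $\mathsf R$ with the following property. The bit $\mathsf R(\mathsf{Sk}(x),\mathsf{Sk}(y))$ equals $0$ with probability at least $\frac35$ whenever $d_X(x,y)\le r$, and it equals $1$ with probability at least $\frac35$ whenever $d_X(x,y)>Dr$. Since $L_1$ is $(O(1),O(1))$-sketchable~\cite{KOR00}, every metric space $X$ is $(O(1),O(\cc_1(X)))$-sketchable.

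Quotients are a basic source of spaces that are hard to embed and to sketch. Khot and Naor~\cite{KN06} used them to prove nonembeddability theorems for three families of metric spaces, which we discuss in turn. In~\cite{KN18} they used them again, to show that the Andoni--Krauthgamer--Razenshteyn characterization~\cite{AKR18} of sketchable norms does not extend to metrics. Here we determine how much distortion these constructions can create.

\subsection{Earthmover distances}
Let $\EMD_m(X)$ be the set of multisets of $m$ points of $X$. We write them as measures $\mu=\sum_{a=1}^m\delta_{x_a}$ and $\nu=\sum_{a=1}^m\delta_{y_a}$, and use the metric
$$
\EMD(\mu,\nu)=\min_{\pi\in S_m}\sum_{a=1}^m d_X(x_a,y_{\pi(a)}).
$$
It follows from~\cite{KN06} that $\cc_1(\EMD_m(L_1))$ is at least a constant multiple of $\log m$. Andoni, Indyk and Krauthgamer~\cite{AIK08} proved that $\cc_1(\EMD_m(\{0,1\}^d))=O(\log m\cdot\log d)$. Approximation $\log m\cdot(\log\log m)^{O(1)}$ was later achieved for streaming by Chen, Jayaram, Levi and Waingarten~\cite{CJLW22}, and for nearest neighbor search by Jayaram, Waingarten and Zhang~\cite{JWZ24}. These two results use trees that depend on the data, so they do not embed the space $\EMD_m$ itself. The following theorem closes the gap.

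\begin{theorem}[optimal embedding of the earthmover distance]\label{thm:emd}
For every metric space $X$ and every $m\in\mathbb N$,
$$
\cc_1\big(\EMD_m(X)\big)\le(1+26\log m)\,\cc_1(X).
$$
\end{theorem}

In particular, the earthmover distance between $m$-point subsets of $\ell_1$ or $\ell_2$ has sketches of size $O(1)$ and approximation $O(\log m)$. By Theorem~\ref{thm:shift} below, over $\ell_1$ no sketch of size $O(1)$ does better.

\medskip
\noindent{\em Asymptotic notation.} We write $a\lesssim b$ or $b\gtrsim a$ if $a\le Cb$ for a universal constant $C$, and $a\asymp b$ if $a\lesssim b\lesssim a$. Logarithms are natural, and $|\cdot|$ denotes the Euclidean norm of a vector.

\subsection{Quotients by finite groups}
Let $\F_2^k$ be the Hamming cube, and let $G\le S_k$ be a transitive group of order at most $2^{k/2}$. By~\cite{KN06} we have $\cc_1(\F_2^k/G)\gtrsim\log k$. The main result of~\cite{KN18} implies that for $\e\in(0,\frac12)$ the $(1-\e)$-snowflake of $\F_2^k/G$, namely this space with its metric raised to the power $1-\e$, has $L_1$ distortion $\gtrsim(\log k)^{1/2-\e}$. Khot and Naor asked in~\cite{KN18} for the sharp bounds. They pointed out that even for the group $C_k$ of cyclic shifts neither estimate was known to be tight.

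Euclidean embeddings of $\R^n/G$ for finite $G\le O(n)$ have been studied in geometry~\cite{Eri18} and in invariant machine learning~\cite{CIMP,CIM24}. The general dimension-free bounds of which we are aware are polynomial in $|G|$. The true behavior is logarithmic.

\begin{theorem}[optimal embeddings of finite quotients]\label{thm:finite}
If a finite group $G$ with $|G|\ge2$ acts by isometries on a metric space $X$, then
$$
\cc_1(X/G)\lesssim\cc_1(X)\log|G|\qquad\text{and}\qquad\cc_2(X/G)\lesssim\cc_2(X)\sqrt{\log|G|}.
$$
\end{theorem}

Thus $\cc_1(\F_2^k/G)\asymp\log k$ for transitive groups of order $k^{O(1)}$. The first estimate of Theorem~\ref{thm:finite} is a consequence of Theorem~\ref{thm:emd}, because
\begin{equation}\label{eq:orbit}
\EMD\Big(\sum_{g\in G}\delta_{gx},\sum_{g\in G}\delta_{gy}\Big)=|G|\,d_{X/G}(Gx,Gy).
\end{equation}
Indeed, every matched pair is at distance at least $d_{X/G}(Gx,Gy)$. If $x,y$ realize this distance, then matching $gx$ with $gy$ gives equality.

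For cyclic shifts we obtain the complete answer to the question of~\cite{KN18}.

\begin{theorem}[snowflakes and sketches of the shift metric]\label{thm:shift}
For every $k\ge2$ and $\e\in[0,1)$,
$$
\cc_1\Big(\F_2^k/C_k,\ d_{\F_2^k/C_k}^{\,1-\e}\Big)\asymp(\log k)^{1-\e}.
$$
Moreover, $\F_2^k/C_k$ is $(O(1),O(\log k))$-sketchable, and if it is $(s,D)$-sketchable, then $sD\gtrsim\log k$.
\end{theorem}

The case $\e=0$ shows that Theorem~\ref{thm:emd} and the first part of Theorem~\ref{thm:finite} are sharp. The case $\e=\frac12$ does the same for the second part, since the square root of the Hamming metric is Euclidean and $\cc_1\le\cc_2$.

\subsection{Flat tori}
A flat torus is the quotient $\R^n/\Lambda$ of Euclidean space by a lattice $\Lambda$ of full rank. Khot and Naor~\cite{KN06} found lattices for which $\cc_1(\R^n/\Lambda)\gtrsim\sqrt n$, and raised the problem of determining the worst case. Haviv and Regev~\cite{HR13} proved that $\cc_2(\R^n/\Lambda)=O(n\sqrt{\log n})$. Agarwal, Regev and Tang~\cite{ART20} improved this to $O(\sqrt{n\log n})$, which is the best bound known to us. We obtain the optimal one.

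\begin{theorem}[optimal embedding of flat tori]\label{thm:torus}
Every lattice $\Lambda\subseteq\R^n$ of full rank satisfies $\cc_2(\R^n/\Lambda)\lesssim\sqrt n$.
\end{theorem}

Eriksson-Bique~\cite{Eri18} proved that flat orbifolds embed with distortion at most exponential in a power of their dimension. In the compact case our theorems give a polynomial bound.

\begin{corollary}\label{cor:orbifold}
If $n\ge2$ and $\Gamma$ is a discrete cocompact group of isometries of $\R^n$, then $\cc_2(\R^n/\Gamma)\lesssim n\sqrt{\log n}$.
\end{corollary}

\begin{proof}
By Bieberbach's theorem, the translations in $\Gamma$ form a lattice $\Lambda$ of full rank, and $G=\Gamma/\Lambda$ is isomorphic to a finite subgroup of $GL_n(\Z)$. Minkowski's bound gives $\log|G|\lesssim n\log n$. Now apply Theorems~\ref{thm:finite} and~\ref{thm:torus} to $\R^n/\Gamma=(\R^n/\Lambda)/G$.
\end{proof}

\begin{question}
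We do not expect Corollary~\ref{cor:orbifold} to be sharp. Does every quotient of $\R^n$ by a closed group of isometries have Euclidean distortion $O(\sqrt n)$? One could ask the same of every $n$-dimensional Alexandrov space of nonnegative curvature; a bound that depends only on $n$ is due to Zolotov~\cite{Zol19}.
\end{question}

\begin{question}
Theorem~\ref{thm:finite} determines the worst case over groups of a given order, but not the distortion for each individual group. For which transitive $G\le S_k$ does the $(1-\e)$-snowflake of $\F_2^k/G$ have $L_1$ distortion of order $(\log|G|)^{1-\e}$?
\end{question}

\subsection{Barycenters versus fixed weights}
The embeddings of~\cite{Cha02,IT03,AIK08} partition the underlying space hierarchically and record the mass of each cell, multiplied by a weight that depends only on the level. It was shown in~\cite{CJLW22} that average distances within the cells make better weights. To prove Theorem~\ref{thm:emd} we record, once for each point of a cell, the {\em vector} from the barycenter of the parent cell to the barycenter of the cell. These vectors depend on one multiset only, and they add up to the points themselves. The resulting mapping never contracts, and its expansion is bounded by a telescoping sum of logarithms of masses, in the spirit of~\cite{FRT04}.

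For Hilbertian targets we use Gaussian kernels at all scales, as do~\cite{HR13,ART20}. As in measured descent~\cite{KLMN05}, the scales receive weights whose sum is bounded. The new ingredient is the choice of weight. We observe an orbit through Gaussian noise and measure how far the posterior barycenter is from that orbit. This quantity controls which pairs of orbits the kernel fails to separate (Lemma~\ref{lem:overlap}). Its total over all scales is $O(n)$ for a lattice and $O(\log|G|)$ for a finite group.

The lower bound in Theorem~\ref{thm:shift} is modeled on the Fourier argument of~\cite{KN06} for quotients by codes. It is converted into a sketching lower bound as in~\cite{AK10}.

\section{Proof of Theorem~\ref{thm:emd}}\label{sec:emd}

An embedding of $X$ induces an embedding of $\EMD_m(X)$ with no larger distortion, so it suffices to treat finite subsets of $L_1$. By the cut decomposition~\cite{DL97}, we may therefore assume that $X=\{0,1\}^N$, with the metric induced by a norm $\|z\|=\sum_{i=1}^N\sigma_i|z_i|$ on $\R^N$, where $\sigma_1,\ldots,\sigma_N>0$.

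\subsection{A random hierarchy of partitions}
Let $\tau_1,\ldots,\tau_N$ be independent exponential random variables with rates $\sigma_1,\ldots,\sigma_N$. For $t\ge0$, let $\mathscr P(t)$ be the partition of $X$ according to those coordinates $i$ for which $\tau_i\le t$. Let $C(x,t)$ be the cell that contains $x$. For a multiset $\mu$ that contains $x$, put
$$
r_{\mu,x}(t)=\frac1{\mu(C(x,t))}\int_{C(x,t)}\|z-x\|\ud\mu(z).
$$

\begin{lemma}\label{lem:entropy}
If $\mu$ has at most $m$ points and contains $x$, then $\int_0^\infty\E\,r_{\mu,x}(t)\ud t\le\log m$.
\end{lemma}

\begin{proof}
Let $f_i(t)<1$ be the fraction of the points of $\mu$ in $C(x,t)$ that differ from $x$ in coordinate $i$. Then $r_{\mu,x}(t)=\sum_i\sigma_if_i(t)$, and $f_i(t)=0$ if $\tau_i\le t$. A clock $i$ that has not yet rung rings at rate $\sigma_i$, and it then multiplies $\mu(C(x,t))$ by $1-f_i(t)$. Hence
$$
-\frac{\mathrm d}{\mathrm dt}\E\log\mu\big(C(x,t)\big)=\E\sum_{i=1}^N\sigma_i\log\frac1{1-f_i(t)}\ge\E\,r_{\mu,x}(t).
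$$
It remains to integrate, using $1\le\mu(C(x,t))\le m$.
\end{proof}

\subsection{The barycentric embedding}
Let $U$ be uniform on $[0,1]$ and independent of the clocks, and put $t_j=2^{j+U}$ for $j\in\Z$. If $\mu(C)>0$, then let $b_\mu(C)\in\R^N$ be the barycenter of the restriction of $\mu$ to $C$. For $C\in\mathscr P(t_j)$, let $\widehat C$ be the cell of $\mathscr P(t_{j-1})$ that contains $C$. Define
$$
\Delta_j(\mu,C)=b_\mu(C)-b_\mu(\widehat C),
$$
with the convention that this is $0$ if $\mu(C)=0$.

For a multiset $\mu$ with at most $m$ points, let $\Psi_j(\mu)$ be the array indexed by the pairs $(C,a)$ with $C\subseteq X$ and $a\in\{1,\ldots,m\}$. Its entry is $\Delta_j(\mu,C)$ if $C\in\mathscr P(t_j)$ and $a\le\mu(C)$, and it is $0$ otherwise. For $\mu\in\EMD_m(X)$ define
$$
\Psi(\mu)=\big(m\,b_\mu(X),(\Psi_j(\mu))_{j\in\Z}\big).
$$
The norm of an array is the sum of the norms of its entries. Almost surely $\mathscr P(t_j)$ is trivial for very negative $j$ and consists of singletons for large $j$, so only finitely many entries are nonzero.

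\begin{lemma}\label{lem:flip}
Suppose that $\mu=\lambda+\delta_x$ and $\nu=\lambda+\delta_y$ have $m$ points each, where $x$ and $y$ differ only in coordinate $i$. Then $\E\|\Psi(\mu)-\Psi(\nu)\|\le(1+26\log m)\sigma_i$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:emd} assuming Lemma~\ref{lem:flip}]
Fix $\mu,\nu\in\EMD_m(X)$. We can turn $\mu$ into $\nu$ by following an optimal matching and changing one coordinate of one point at a time. So Lemma~\ref{lem:flip} gives
$$
\E\|\Psi(\mu)-\Psi(\nu)\|\le(1+26\log m)\EMD(\mu,\nu).
$$
The random arrays lie in an $L_1$ space, so it remains to show that almost surely $\EMD(\mu,\nu)\le\|\Psi(\mu)-\Psi(\nu)\|$.

Go through the partitions $\mathscr P(t_j)$ from the finest to the coarsest. In each cell, match as many of the remaining points of $\mu$ and $\nu$ as possible. Every cell $C$ then contains exactly $m_C=\min\{\mu(C),\nu(C)\}$ matched pairs. For a matched pair $(x,y)$, telescoping gives
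$$
x-y=b_\mu(X)-b_\nu(X)+\sum_{j\in\Z}\Big(\Delta_j\big(\mu,C(x,t_j)\big)-\Delta_j\big(\nu,C(y,t_j)\big)\Big).
$$
Apply the triangle inequality, separating the two terms at level $j$ only if the two cells differ, and sum over the pairs. The cost of the matching is at most $m\|b_\mu(X)-b_\nu(X)\|$ plus
$$
\sum_{j\in\Z}\sum_{C\in\mathscr P(t_j)}\Big(m_C\|\Delta_j(\mu,C)-\Delta_j(\nu,C)\|+(\mu(C)-m_C)\|\Delta_j(\mu,C)\|+(\nu(C)-m_C)\|\Delta_j(\nu,C)\|\Big).
$$
This total equals $\|\Psi(\mu)-\Psi(\nu)\|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:flip}]
The first entry of $\Psi$ contributes $\sigma_i$. Write $C_j=C(x,t_j)$, $n_j=\mu(C_j)$ and $r=r_{\mu,x}$.

Suppose first that $t_j<\tau_i$. Then $x$ and $y$ share their cells at levels $j-1$ and $j$. The barycenters of these two cells move by $(y-x)/n_{j-1}$ and $(y-x)/n_j$, respectively. No other barycenter at these levels moves, and no mass changes. Therefore
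$$
\|\Psi_j(\mu)-\Psi_j(\nu)\|=n_j\Big(\frac{\sigma_i}{n_j}-\frac{\sigma_i}{n_{j-1}}\Big)+(n_{j-1}-n_j)\frac{\sigma_i}{n_{j-1}}=2\sigma_i\Big(1-\frac{n_j}{n_{j-1}}\Big)\le2\sigma_i\log\frac{n_{j-1}}{n_j}.
$$
Together, these levels contribute at most $2\sigma_i\log m$.

At the levels with $t_j\ge\tau_i$ we compare both $\mu$ and $\nu$ to $\lambda$. If $\lambda(C_j)>0$, then
$$
\lambda(C_j)\|b_\mu(C_j)-b_\lambda(C_j)\|=\|x-b_\mu(C_j)\|\le r(t_j),
$$
and likewise at level $j-1$. So adding $x$ to $\lambda$ changes the entries $(C,a)$ of $\Psi_j$ with $a\le\lambda(C)$ by at most $r(t_j)+r(t_{j-1})$ in total. It also creates one new entry, whose norm is $\|\Delta_j(\mu,C_j)\|\le r(t_j)+r(t_{j-1})$. It follows that
\begin{equation}\label{eq:late}
\sum_{j:\,t_j\ge\tau_i}\|\Psi_j(\mu)-\Psi_j(\lambda)\|\le4\sum_{j\in\Z}r(t_j)\1_{\{\tau_i\le2t_j\}}.
\end{equation}

Let $\mu^*$ be the restriction of $\mu$ to $\{z:z_i=x_i\}$, and put $r^*=r_{\mu^*,x}$. Fix $t>0$. On the event $\{\tau_i\le t\}$ we have $r(t)=r^*(t)$, and $r^*(t)$ is independent of $\tau_i$. On the event $\{\tau_i>t\}$ the value of $r(t)$ is determined by the other clocks, and $\PP[\tau_i\le2t\mid\tau_i>t]\le\sigma_it$. Consequently,
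$$
\E\big[r(t)\1_{\{\tau_i\le2t\}}\big]\le\sigma_it\big(\E\,r^*(t)+\E\,r(t)\big).
$$
Every measurable $g\ge0$ satisfies $\E\sum_jt_jg(t_j)=\frac1{\log2}\int_0^\infty g(t)\ud t$. So, by Lemma~\ref{lem:entropy}, the expectation of~\eqref{eq:late} is at most $\frac8{\log2}\sigma_i\log m\le12\sigma_i\log m$. The same bound holds with $\nu$ in place of $\mu$. Adding the four contributions proves the lemma.
\end{proof}

\section{Proofs of Theorems~\ref{thm:finite} and~\ref{thm:torus}}

It remains to prove the Hilbertian statements. Throughout this section $\kappa=2^{-14}$, and a {\em scale} is a number in $2^{\Z}$.

\subsection{Gaussian preliminaries}
Let $\Gamma$ be either a finite subgroup of $O(n)$ or a lattice of full rank that acts on $\R^n$ by translations. Write $d(x,y)=\dist(x,\Gamma y)$. Let $B_t$ be a centered Gaussian vector with covariance $t\,\mathrm{Id}$ and density $\varphi_t$. Define
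$$
p_t^x(q)=\sum_{g\in\Gamma}\varphi_t(q-gx),\qquad\M_t^x(q)=q+t\nabla\log p_t^x(q)=\frac1{p_t^x(q)}\sum_{g\in\Gamma}\varphi_t(q-gx)\,gx.
$$
The function $p_t^x$ is $\Gamma$-invariant, and $\M_t^x(gq)=g\M_t^x(q)$. Invariant functions are always integrated over a fundamental domain, so that $\int fp_t^x=\E f(x+B_t)$.

The unit vector $\Phi_t(x)=\sqrt{p_t^x}\in L_2$ depends only on the orbit of $x$. Put
$$
h_t(x,y)=\|\Phi_t(x)-\Phi_t(y)\|_2,\qquad\rho(t)=\int\sqrt{p_t^xp_t^y}=1-\tfrac12h_t(x,y)^2.
$$
By Cauchy--Schwarz, $\rho(t)\ge\int_{\R^n}\sqrt{\varphi_t(q-x)\varphi_t(q-y)}\ud q=e^{-|x-y|^2/8t}$. Hence
\begin{equation}\label{eq:lip}
h_t(x,y)\le\frac{d(x,y)}{2\sqrt t}.
\end{equation}
The heat equation $\partial_tp=\frac12\Delta p$ and integration by parts give
\begin{equation}\label{eq:dissipation}
\rho'(t)=\frac18\int\sqrt{p_t^xp_t^y}\,\Big|\nabla\log\frac{p_t^x}{p_t^y}\Big|^2=\frac1{8t^2}\int\sqrt{p_t^xp_t^y}\,|\M_t^x-\M_t^y|^2.
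\end{equation}
So $h_t(x,y)$ is nonincreasing in $t$. For distinct orbits it tends to $\sqrt2$ as $t\to0$. There is therefore a smallest scale $T_0=T_0(x,y)$ with $h_{T_0}(x,y)\le\kappa$. Using~\eqref{eq:lip} at $T_0/2$, we have
\begin{equation}\label{eq:T0}
h_{T_0}(x,y)\le\kappa<h_{T_0/2}(x,y)\qquad\text{and}\qquad d(x,y)\ge\kappa\sqrt{T_0}.
\end{equation}

Our weights are defined by
$$
e_t(x)=\E\dist\big(\M_t^x(x+B_t),\Gamma x\big)^2,\qquad w_T(x)=\frac1{T^2}\int_T^{2T}e_t(x)\ud t.
$$

\begin{lemma}\label{lem:overlap}
If $h_T(x,y)\le1$, then $d(x,y)\le\sqrt T\big(2\sqrt{w_T(x)}+2\sqrt{w_T(y)}+6h_T(x,y)\big)$.
\end{lemma}

\begin{proof}
At every point $q$ we have
$$
d(x,y)\le\dist(\M_t^x,\Gamma x)+\dist(\M_t^y,\Gamma y)+|\M_t^x-\M_t^y|.
$$
Integrate this against $\sqrt{p_t^xp_t^y}$. By Cauchy--Schwarz and~\eqref{eq:dissipation},
$$
\rho(t)d(x,y)\le\sqrt{e_t(x)}+\sqrt{e_t(y)}+t\sqrt{8\rho(t)\rho'(t)}.
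$$
For $t\in[T,2T]$ we have $\rho(t)\ge\frac12$, so $d(x,y)\le2\sqrt{e_t(x)}+2\sqrt{e_t(y)}+8T\sqrt{\rho'(t)}$. Average over $t\in[T,2T]$, using Cauchy--Schwarz and $\int_T^{2T}\rho'\le\frac12h_T(x,y)^2$.
\end{proof}

\subsection{Lattices}
Let $\Gamma=\Lambda$ be a lattice. Then $e_t$ and $w_T$ do not depend on $x$. Write $p_t=p_t^0$ and $S_t(q)=q-\M_t^0(q)=-t\nabla\log p_t(q)$. The vector field $S_t$ is periodic, and $S_t(B_t)$ is the conditional expectation of $B_t$ given its class modulo $\Lambda$. The normalized Fisher information matrix is
$$
J_t=\frac1t\E\big[S_t(B_t)S_t(B_t)^{\mathsf T}\big].
$$

\begin{lemma}\label{lem:lattice}
The following assertions hold.
\begin{enumerate}
\item[(i)] $\sum_Tw_T\le8n$, where the sum is over all scales.
\item[(ii)] $0\preceq J_{2t}\preceq J_t\preceq\mathrm{Id}$, and $J_t\to0$ as $t\to\infty$.
\item[(iii)] $\big|h_t(x,x+v)-\frac1{2\sqrt t}\sqrt{\langle J_tv,v\rangle}\big|\le|v|^2/t$ for all $x,v\in\R^n$.
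\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:torus} assuming Lemma~\ref{lem:lattice}]
For each scale $T$ put $\omega_T=w_{2T}+\tr(J_T-J_{2T})\ge0$, so that $\sum_T\omega_T\le9n$. Define
$$
F(x)=\bigoplus_T\sqrt{T\omega_T}\,\big(\Phi_T(x)-\Phi_T(0)\big).
$$
By~\eqref{eq:lip}, $F$ is $\frac32\sqrt n$-Lipschitz on $\R^n/\Lambda$.

Fix $x$ and $y=x+v$ with $|v|=d(x,y)=d>0$. Write $h_t=h_t(x,y)$ and $s=T_0/2$. We must show that $\|F(x)-F(y)\|^2=\sum_TT\omega_Th_T^2\gtrsim d^2$. Lemma~\ref{lem:overlap} gives $d\le\sqrt{T_0}(4\sqrt{w_{T_0}}+6\kappa)$.

If $w_{T_0}\ge\kappa^2$, then $d^2\le100T_0w_{T_0}$. The scale $s$ alone then contributes at least $sw_{T_0}\kappa^2\gtrsim d^2$.

Otherwise $d\le10\kappa\sqrt{T_0}$, so that $d^2/s\le200\kappa^2\le\kappa/2$. Since $h_s>\kappa$, part (iii) gives
$$
\langle J_sv,v\rangle\ge\kappa^2s\ge\frac{d^2}{200}.
$$
Let $\mathscr T$ be the set of scales $T\ge s$ with $\langle J_Tv,v\rangle\ge d^2/400$. By (ii), it is a finite set of consecutive scales that starts at $s$. Hence
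$$
\sum_{T\in\mathscr T}\omega_T\ge\sum_{T\in\mathscr T}\frac{\langle(J_T-J_{2T})v,v\rangle}{d^2}\ge\frac1{400}.
$$
For $T\in\mathscr T$, part (iii) gives $h_T\ge\frac d{40\sqrt T}-\frac{d^2}T\ge\frac d{80\sqrt T}$, because $d/\sqrt T\le15\kappa$. So $\sum_{T\in\mathscr T}T\omega_Th_T^2\gtrsim d^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lattice}]
Let $Z(q)$ be a shortest vector in $q+\Lambda$. We first check that
\begin{equation}\label{eq:SZ}
|S_t(q)|\le|Z(q)|.
\end{equation}
This combines Banaszczyk's inequality~\cite{Ban93} with a gradient estimate of Hamilton's type~\cite{Ham93}, and both have a short proof here. By Jensen's inequality, every $q,u\in\R^n$ satisfy
$$
p_t(q+u)\ge p_t(q)\exp\Big(-\frac{\langle S_t(q),u\rangle}t-\frac{|u|^2}{2t}\Big).
$$
Since $S_t(0)=0$, using this at the origin gives $p_t(q)\ge p_t(0)e^{-|Z(q)|^2/2t}$. The Fourier coefficients of $p_t$ are positive, so $p_t\le p_t(0)$. The choice $u=-S_t(q)$ thus gives $p_t(0)\ge p_t(q)e^{|S_t(q)|^2/2t}$. These two estimates imply~\eqref{eq:SZ}.

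Put $D(t)=\int|Z|^2p_t$, so that $0\le D(t)\le nt$. The periodic function $|Z|^2$ is Lipschitz, and its gradient is $2Z$ almost everywhere. Integration by parts therefore gives
$$
tD'(t)=\frac t2\int|Z|^2\Delta p_t=\int\langle Z,S_t\rangle p_t.
$$
Because $q-Z(q)\in\Lambda$, we have $\dist(\M_t^0(q),\Lambda)\le|Z(q)-S_t(q)|$. By~\eqref{eq:SZ},
$$
e_t\le\int|Z-S_t|^2p_t\le2D(t)-2tD'(t)=-2t^2\Big(\frac{D(t)}t\Big)'.
$$
Hence $\sum_Tw_T\le4\int_0^\infty e_t\,t^{-2}\ud t\le8n$, which is (i).

Conditional expectation is a contraction, so $J_t\preceq\mathrm{Id}$. By~\eqref{eq:SZ} the field $S_t$ is bounded uniformly in $t$, so $J_t\to0$. The monotonicity is Stam's argument~\cite{Sta59}. Let $B,B'$ be independent copies of $B_t$. By the tower property, $S_{2t}(B+B')$ is the conditional expectation of $S_t(B)+S_t(B')$ given the class of $B+B'$. The two summands are independent and centered, so $2tJ_{2t}\preceq tJ_t+tJ_t$. This proves (ii).

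For (iii), let primes denote derivatives in $a$ of $p=p_t^{x+av}$. Then $p'/p$ and $p''/p$ are conditional expectations of $\xi|v|/\sqrt t$ and $(\xi^2-1)|v|^2/t$, respectively, where $\xi$ is a standard Gaussian. We have $\|(\sqrt p)'\|_2^2=\langle J_tv,v\rangle/(4t)$, and
$$
\|(\sqrt p)''\|_2=\Big\|\sqrt p\,\Big(\frac{p''}{2p}-\frac{(p')^2}{4p^2}\Big)\Big\|_2\le\Big(\frac{\sqrt2}2+\frac{\sqrt3}4\Big)\frac{|v|^2}t.
$$
Taylor's theorem now gives (iii).
\end{proof}

\subsection{Finite groups}
To prove the second estimate of Theorem~\ref{thm:finite}, we may assume that $X$ is finite, since every finite subset lies in a finite invariant subset. Given an embedding $f$ of $X$ into Euclidean space, consider $x\mapsto|G|^{-1/2}(f(gx))_{g\in G}$. This mapping has no larger distortion, and it intertwines the action on $X$ with an action by permutations of coordinates. So it suffices to show that $\cc_2(\R^n/G)\lesssim\sqrt{1+\log|G|}$ for every finite $G\le O(n)$.

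Take $\Gamma=G$, and define
$$
V_t(x)=\E|\M_t^x(x+B_t)-x|^2,\qquad W_T(x)=\frac{V_{2T}(x)}T.
$$
By symmetry, $V_t(x)$ is the minimum mean square error of estimating a uniformly random point of $Gx$ from its sum with $B_t$. So it is nondecreasing in $t$. Since $e_t\le V_t$, we get $w_T\le W_T$. The identity of Guo, Shamai and Verd\'u~\cite{GSV05} says that $\frac12\int_a^\infty V_t(x)t^{-2}\ud t$ is the mutual information between this random point and its sum with $B_a$. This is at most $\log|G|$, so
\begin{equation}\label{eq:budget}
\sum_TW_T(x)\le4\int_0^\infty V_t(x)\frac{\mathrm dt}{t^2}\le8\log|G|.
\end{equation}
We also need the implication
\begin{equation}\label{eq:gap}
|gx-x|\le\sqrt t\implies|gx-x|\le3\sqrt{V_t(x)}.
\end{equation}
To see it, integrate the inequality $|gx-x|\le|\M_t^x(q)-x|+|\M_t^x(q)-gx|$ over $\R^n$ against the function $\sqrt{\varphi_t(q-x)\varphi_t(q-gx)}$. This gives $e^{-1/8}|gx-x|\le2\sqrt{V_t(x)}$.

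For each scale $T$ and each $K\in\{\kappa^2,2\kappa^2,4\kappa^2,\ldots\}$, define
$$
A_{T,K}=\{x\in\R^n:W_T(x)<K\},\qquad\psi_{T,K}(x)=\min\Big\{1,\frac{\dist(x,A_{T,K})}{\kappa\sqrt T}\Big\}.
$$
The set $A_{T,K}$ is $G$-invariant and contains $0$. Let $\Pi$ be the orthogonal projection onto the space of $G$-fixed vectors, and put
$$
F(x)=\Pi x\oplus\bigoplus_{T,K}\sqrt{KT}\,\psi_{T,K}(x)\,\Phi_{T/2}(x).
$$
This mapping is $G$-invariant, and $F(0)=0$.

By~\eqref{eq:lip}, the summand indexed by $(T,K)$ is $O(\sqrt K)$-Lipschitz. It vanishes on $A_{T,K}$, so along any line its derivative vanishes at almost every point of $A_{T,K}$. At almost every point $z$ of a line, the squared norms of the derivatives of all the summands therefore add up to at most a constant multiple of
$$
1+\sum_T\sum_{K\le W_T(z)}K\le1+2\sum_TW_T(z)\stackrel{\eqref{eq:budget}}{\lesssim}1+\log|G|.
$$
So $F$ is well defined and $O(\sqrt{1+\log|G|})$-Lipschitz. The following lemma completes the proof of Theorem~\ref{thm:finite}.

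\begin{lemma}\label{lem:lower}
Every $x,y\in\R^n$ satisfy $\|F(x)-F(y)\|\gtrsim d(x,y)$.
\end{lemma}

\begin{proof}
Assume that $v=y-x$ satisfies $|v|=d(x,y)=d>0$, and write $h_t=h_t(x,y)$. If $u,u'$ are unit vectors and $0\le b\le1$, then $\|u-bu'\|\ge\frac12\|u-u'\|$. Hence
\begin{equation}\label{eq:active}
\max\{\psi_{T,K}(x),\psi_{T,K}(y)\}=1\implies\|F(x)-F(y)\|\ge\tfrac12\sqrt{KT}\,h_{T/2}.
\end{equation}

\smallskip\noindent{\em Case 1: $d>30\kappa\sqrt{T_0}$.}
Choose $K$ with $d^2/200\le KT_0\le d^2/100$; this is possible because $d^2/(100T_0)>\kappa^2$. Suppose that $\psi_{T_0,K}$ is less than $1$ at both $x$ and $y$. Then there are $x',y'\in A_{T_0,K}$ within distance $\kappa\sqrt{T_0}$ of $x$ and $y$, respectively. By~\eqref{eq:lip} and~\eqref{eq:T0} we have $h_{T_0}(x',y')\le2\kappa$. So Lemma~\ref{lem:overlap} gives
$$
d-2\kappa\sqrt{T_0}\le d(x',y')\le4\sqrt{KT_0}+12\kappa\sqrt{T_0}\le\tfrac25d+12\kappa\sqrt{T_0},
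$$
which contradicts the assumption of this case. Thus~\eqref{eq:active} applies, and $\|F(x)-F(y)\|\gtrsim\kappa d$.

\smallskip\noindent{\em Case 2: $d\le30\kappa\sqrt{T_0}$.}
Call a scale $T$ {\em quiet} if $\psi_{T,\kappa^2}$ is less than $1$ at both $x$ and $y$. Put $T_*=2^{-12}T_0$. If some scale in $[T_*,T_0]$ is not quiet, then~\eqref{eq:T0} and~\eqref{eq:active} give $\|F(x)-F(y)\|\gtrsim\sqrt{T_0}\gtrsim d$. So assume that all these scales are quiet. Let $T_1>T_0$ be the next scale that is not quiet, with $T_1=\infty$ if there is none.

We first show that the two orbits have no distances at the intermediate scales. If $T$ is quiet, then there is a point $x'$ with
\begin{equation}\label{eq:quiet}
|x-x'|<\kappa\sqrt T\qquad\text{and}\qquad V_{2T}(x')<\kappa^2T.
\end{equation}
If $|gx-x|\le\sqrt T$, then $|gx'-x'|\le\sqrt{2T}$. So~\eqref{eq:gap}, applied to $x'$, gives $|gx-x|\le5\kappa\sqrt T\le\sqrt{T/2}$. The same reasoning applies to $y$. Iterate it down to the scale $T_*$, and note that $5\kappa\sqrt{T_*}\le d/10$ by~\eqref{eq:T0}. We conclude that for $z\in\{x,y\}$ and every scale $T\in[T_*,T_1)$,
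\begin{equation}\label{eq:rigid}
|gz-z|\le\sqrt T\implies|gz-z|\le\frac d{10}.
\end{equation}

Let $H=\{g\in G:|gx-x|\le d/10\}$. Since $d/5\le\sqrt{T_0}$, it follows from~\eqref{eq:rigid} that $H$ is a subgroup. For $g\in H$ we have $|gy-y|\le2.1d\le\sqrt{T_0}$. Hence $|gy-y|\le d/10$, and so $|gv-v|\le d/5$. The orthogonal projection $\bar v=\frac1{|H|}\sum_{g\in H}gv$ of $v$ onto the $H$-fixed vectors therefore satisfies $|\bar v|\ge\frac45d$.

If $T_1=\infty$, then $H=G$ by~\eqref{eq:rigid}, and $\|F(x)-F(y)\|\ge|\Pi v|\ge\frac45d$.

Otherwise put $T=T_1/2\ge T_0$. By~\eqref{eq:active} at the scale $T_1$, it suffices to show that $h_T\gtrsim d/\sqrt T$. We do so by exhibiting an invariant test function. The scale $T$ is quiet, so choose $x'$ as in~\eqref{eq:quiet}, and put
$$
\Omega=\big\{q\in\R^n:|\M_T^{x'}(q)-x'|<\tfrac14\sqrt T\big\},\qquad f_0(q)=\operatorname{sign}\langle q-x,\bar v\rangle.
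$$
If $q$ and $gq$ both lie in $\Omega$, then $|gx'-x'|<\frac12\sqrt T$ by the equivariance of $\M_T^{x'}$. Hence $g\in H$ by~\eqref{eq:rigid}, and so $f_0(gq)=f_0(q)$. There is therefore a $G$-invariant function $f:\R^n\to[-1,1]$ that equals $f_0$ on $\Omega$ and vanishes outside $G\Omega$.

By Markov's inequality, $\PP[x'+B_T\notin\Omega]\le16\kappa^2$. For $a\in[0,1]$, the point $x+av$ is within distance $31\kappa\sqrt T$ of $x'$. So the laws of $x+av+B_T$ and $x'+B_T$ are at total variation distance at most $31\kappa$, and $\PP[x+av+B_T\notin\Omega]\le32\kappa$. Every bounded measurable $\phi$ satisfies
$$
\frac{\mathrm d}{\mathrm da}\E\phi(x+av+B_T)=\frac1T\E\big[\phi(x+av+B_T)\langle B_T,v\rangle\big].
$$
Apply this to $\phi=f-f_0$ and use Cauchy--Schwarz. Computing the derivative for $f_0$ explicitly, with $\langle v,\bar v\rangle=|\bar v|^2$, we get
$$
\frac{\mathrm d}{\mathrm da}\E f(x+av+B_T)\ge\sqrt{\frac2\pi}\,e^{-a^2|\bar v|^2/2T}\frac{|\bar v|}{\sqrt T}-2\sqrt{32\kappa}\,\frac d{\sqrt T}\ge\frac d{2\sqrt T}.
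$$
Integration over $a\in[0,1]$ yields $\frac d{2\sqrt T}\le\int f\,(p_T^y-p_T^x)\le\int|p_T^y-p_T^x|\le2h_T$.
\end{proof}

\section{Proof of Theorem~\ref{thm:shift}}

Write $Q=\F_2^k/C_k$, and denote its metric by $d$. We may assume that $k$ is larger than a universal constant.

Theorem~\ref{thm:finite} gives $\cc_1(Q)\lesssim\log k$, and hence also the asserted sketch. The upper bound for snowflakes follows because snowflakes of finite subsets of $L_1$ embed isometrically into $L_1$. This classical fact~\cite{DL97} is visible in Section~\ref{sec:emd}: the partition $\mathscr P(t)$ separates $x$ and $y$ with probability $1-e^{-t\|x-y\|}$, and for $\e\in(0,1)$ the integral of this against $t^{\e-2}\ud t$ is proportional to $\|x-y\|^{1-\e}$.

The lower bounds are consequences of the following lemma.

\begin{lemma}\label{lem:mix}
For large $k$ and every $j\ge1$, there are identically distributed random orbits $\OO,\OO',\OO_j\in Q$, with $\OO'$ independent of $\OO$, that have the following properties.
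\begin{enumerate}
\item[(i)] $\PP[d(\OO,\OO')\le k/4]\le1/k$.
\item[(ii)] $\E\,d(\OO,\OO_j)\lesssim jk/\log k$.
\item[(iii)] $|\mathrm{Cov}(f(\OO),g(\OO_j))|\le e^{-j}\sqrt{\mathrm{Var}f(\OO)\,\mathrm{Var}\,g(\OO)}$ for all $f,g:Q\to\R$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:shift} assuming Lemma~\ref{lem:mix}]
By (iii) with $j=1$, every $f:Q\to\{0,1\}$ satisfies
$$
\E|f(\OO)-f(\OO_1)|\ge(1-e^{-1})\,\E|f(\OO)-f(\OO')|.
$$
By the cut decomposition, this extends to mappings into $L_1$. Apply it to an embedding of the $(1-\e)$-snowflake with distortion $\alpha$. By (i), (ii) and Jensen's inequality, $\alpha(k/\log k)^{1-\e}\gtrsim k^{1-\e}$, as required.

Suppose next that $Q$ is $(s,D)$-sketchable, and take $j=s+5$. By (ii), there is $r\lesssim sk/\log k$ such that $\PP[d(\OO,\OO_j)\le r]\ge0.99$. Assume for contradiction that $Dr\le k/4$. Then the sketch at scale $r$ outputs $0$ on $(\OO,\OO_j)$ with probability at least $0.59$. By (i), it outputs $0$ on $(\OO,\OO')$ with probability at most $0.41$.

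For a fixed mapping $\mathsf{Sk}$, however, the indicator of the output $0$ on a pair $(x,y)$ is
$$
\sum_{b\in\{0,1\}^s}\1_{\{\mathsf{Sk}(x)=b\}}\1_{\{\mathsf R(b,\mathsf{Sk}(y))=0\}}.
$$
So by (iii) the two probabilities differ by at most $2^se^{-j}\le e^{-5}$, a contradiction. Hence $Dr>k/4$, and $sD\gtrsim\log k$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mix}]
Put $m=\lceil32\log k\rceil$. For a constant $c\in(0,1)$, call $w=(w_0,\ldots,w_m)\in\Z^{m+1}$ {\em short} if
$$
|w_0|\le m^4\qquad\text{and}\qquad\sum_{i=1}^m\sqrt{|w_i|}\le cm.
$$
For every $\lambda>0$, the number of possibilities for $(w_1,\ldots,w_m)$ is at most $\big(e^{\lambda c}\sum_{l\in\Z}e^{-\lambda\sqrt{|l|}}\big)^m$. Choose a large universal $\lambda$, and then a small universal $c$, so that this is at most $e^{m/100}\le2k^{1/3}$.

Let $a_1,\ldots,a_m$ be independent and uniform modulo $k$. A nonzero short $w$ satisfies
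\begin{equation}\label{eq:dual}
w_0+\sum_{i=1}^ma_iw_i\equiv0\pmod k
\end{equation}
with probability at most $m^2/k$. Indeed, if $w_i\ne0$ for some $i\ge1$, then $\gcd(w_i,k)\le m^2$. Otherwise $0<|w_0|<k$, and~\eqref{eq:dual} is impossible. Since $6m^6k^{-2/3}<1$ for large $k$, we can fix $a_1,\ldots,a_m$ so that no nonzero short vector satisfies~\eqref{eq:dual}.

Let $\mathbb T=\R/\Z$ and $\gamma=\frac1k(1,a_1,\ldots,a_m)\in\mathbb T^{m+1}$. For $u=(u_0,\ldots,u_m)\in\mathbb T^{m+1}$, let $i\in\{1,\ldots,m\}$ be the index for which $u_0\in[\frac{i-1}m,\frac im)$. Put $\beta(u)=1$ if $u_i\in[0,\frac12)$, and $\beta(u)=0$ otherwise. Define
$$
\xi(u)=\big(\beta(u+l\gamma)\big)_{l\in\Z/k\Z}\in\F_2^k.
$$
Thus $\xi(u+\gamma)$ is a cyclic shift of $\xi(u)$.

Let $u,u'$ be independent and uniform on $\mathbb T^{m+1}$. Let $\eta_0,\ldots,\eta_m$ be symmetric $\frac12$-stable random variables, independent of each other and of $u,u'$, such that
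$$
\E e^{2\pi\sqrt{-1}\,l\eta_i}=e^{-\theta_i\sqrt{|l|}},\qquad\theta_0=\frac j{m^2},\qquad\theta_1=\cdots=\theta_m=\frac j{cm}.
$$
Let $\OO,\OO',\OO_j$ be the orbits of $\xi(u),\xi(u'),\xi(u+\eta)$, respectively.

To prove (i), condition on $u$ and $u_0'$. The bits of $\xi(u')$ are then unbiased, and they split into $m$ independent blocks, each of size at most $2k/m$. By Hoeffding's inequality, the Hamming distance between $\xi(u)$ and $\xi(u')$ is at most $k/4$ with probability at most $e^{-m/16}\le k^{-2}$. Each shift of $\xi(u')$ has the same law as $\xi(u')$, so a union bound over the $k$ shifts gives (i).

For (ii), let $\|z\|_{\mathbb T}$ be the distance from $z$ to $\Z$. The Fourier series
$$
\|z\|_{\mathbb T}=\frac2{\pi^2}\sum_{l\ge1\text{ odd}}\frac{1-\cos2\pi lz}{l^2}
$$
shows that $\E\|\eta_i\|_{\mathbb T}\le\theta_i$. Each bit of $\xi(u+\eta)$ therefore differs from the corresponding bit of $\xi(u)$ with probability at most $m\theta_0+2\theta_1\lesssim j/m$. This gives (ii).

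Finally, a function of the orbit of $\xi(u)$ is invariant under translation by $\gamma$. So its Fourier transform on $\mathbb T^{m+1}$ is supported on the solutions $w$ of~\eqref{eq:dual}. No nonzero solution is short, so convolution with the law of $\eta$ multiplies each nonconstant term by $\exp(-\sum_{i=0}^m\theta_i\sqrt{|w_i|})\le e^{-j}$. Parseval's identity and Cauchy--Schwarz now give (iii).
\end{proof}

\end{document}
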